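\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newfont{\cyr}{wncyr10}
\newcommand{\Sha}{\mbox{\cyr Sh}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\bT}{\mathbf T}
\newcommand{\bTb}{\bar{\mathbf T}}
\newcommand{\bH}{\mathbf H}
\newcommand{\bG}{\mathbf G}
\newcommand{\cU}{\mathcal U}
\newcommand{\pn}{\mathcal N}
\newcommand{\pg}{\mathcal G}
\newcommand{\gp}{\mathfrak P}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak N}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\Frob}{\mathrm{Fr}}
\newcommand{\ch}{\mathrm{char}}
\newcommand{\len}{\mathrm{length}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\f}{\mathrm f}
\newcommand{\tr}{\mathrm{tr}}

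\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\renewcommand{\labelenumi}{(\alph{enumi})}
\renewcommand{\theTheorem}{\Alph{Theorem}}

\begin{document}
\title{The Heegner point main conjecture at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Perrin-Riou's main conjecture compares Heegner points with the Selmer group of an elliptic curve $E/\Q$ over the anticyclotomic $\Z_p$-extension of an imaginary quadratic field $K$. We prove it for $p=2$, with no hypothesis on the Galois module $E[2]$, on the class number of $K$, or on the decomposition of $2$ in $K$. We also treat multiplicative reduction at $2$, and twists by ring class characters of $2$-power order. We first prove one divisibility, integrally and for every $p$. A congruence between Kolyvagin systems then reduces the equality to the Birch and Swinnerton-Dyer formula for one quadratic twist of rank one, which is supplied by recent theorems of Smith and of OpenAI.
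\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper develops a form of Kolyvagin's argument which loses no power of $p$, whatever the Galois action on $E[p]$ may be. We use it to prove the main conjecture for Heegner points at $p=2$.

Let $E/\Q$ be an elliptic curve of conductor $N$. Let $K$ be an imaginary quadratic field, of discriminant $D$, in which all primes dividing $N$ split. Choose an ideal $\gn$ with $\cO_K/\gn\cong\Z/N\Z$, and a nonconstant map $\pi:X_0(N)\to E$ over $\Q$ with $\pi(\infty)=0$. Write $c_\pi$ for its Manin constant. For $r$ prime to $N$ let $\cO_r$ be the order of conductor $r$, let $K[r]$ be its ring class field, and put
$$y_r=\pi\big([\C/\cO_r\to\C/(\gn\cap\cO_r)^{-1}]\big)\in E(K[r]).$$

Let $p$ be a prime. Let $K_\infty=\bigcup K_i$ be the anticyclotomic $\Z_p$-extension of $K$, with group $\Gamma$, and put $\Lambda=\Z_p[[\Gamma]]$. Let $\iota$ be the involution of $\Lambda$ which inverts $\Gamma$. Set $T=T_p(E)$ and
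$$S=\varprojlim S_p(E/K_i),\qquad X=\Hom\big(\Sel_{p^\infty}(E/K_\infty),\Q_p/\Z_p\big),$$
where $S_p$ is the compact $p$-power Selmer group.

Suppose that $E$ has good ordinary reduction at $p$. Let $H_i\subset E(K_i)\otimes\Z_p$ be the $\Lambda$-module generated by the norms of $y_{p^j}$ from $K[p^j]$ to $K[p^j]\cap K_\infty$, for those $j\ge0$ for which the latter field lies in $K_i$. Put $\bH=\varprojlim H_i\subset S$. The conjecture of Perrin-Riou \cite{PR}, in the form given in \cite{How}, is that $X$ is pseudo-isomorphic to $\Lambda\oplus M\oplus M$ for a torsion module $M$ whose characteristic ideal satisfies
\begin{equation}\label{MC}
\ch(S/\bH)=c_\pi\cdot\ch(M).
\end{equation}

Following Bertolini \cite{Ber}, Howard \cite[Theorem B]{How} obtained this structure for $X$ and showed that $\ch(M)$ divides $\ch(S/\bH)$. He assumed that $p$ is odd and prime to $D$ and to the class number, that $D\ne-3,-4$, and that $G_K\to\Aut(T)$ is onto. The first cases of equality are due to Wan \cite{Wan}, on Shimura curves, and to Burungale, Castella and Kim \cite{BCK}. For primes which split in $K$ it is now known in wide generality. See \cite{BCS,YZ} when $E[p]$ is irreducible, \cite{CGLS,CGS} when it is reducible, and \cite{CS2} for an equivariant refinement. All of these works take $p$ odd.

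Our first result removes the extra hypotheses from Howard's theorem and accounts for the Manin constant.

\begin{Theorem}\label{A}
Let $p$ be any prime of good ordinary reduction. Then $S$ is torsion-free of rank one, $\bH$ is free of rank one, and there is a finitely generated torsion $\Lambda$-module $M$ such that
\begin{enumerate}
\item $\ch(M)=\ch(M)^\iota$,
\item $X\sim\Lambda\oplus M\oplus M$,
\item $c_\pi\cdot\ch(M)$ divides $\ch(S/\bH)$.
\end{enumerate}
\end{Theorem}

The main result is the following.

\begin{Theorem}\label{B}
If $p=2$ and $E$ has good ordinary reduction at $2$, then \eqref{MC} holds.
\end{Theorem}

Thus $E$ may have rational $2$-torsion or complex multiplication, and its rank over $K$ is arbitrary. The prime $2$ may be split, inert or ramified in $K$. The equality includes the $\mu$-invariants.

The method also allows $2$ to divide $N$ exactly once. The module $\bH$ is then generated by the norm-compatible CM points of Section \ref{mult}, and a trivial zero can occur. Let $\gamma_v$ generate the decomposition group in $\Gamma$ of a prime $v\mid2$. Put $\mathcal E=\gamma_v-1$ if the reduction is split. If it is nonsplit, put $\mathcal E=\gamma_v+1$ when the residue field of $v$ grows in $K_\infty$, and $\mathcal E=1$ when it does not.

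\begin{Theorem}\label{Cm}
If $p=2$ and $E$ has multiplicative reduction at $2$, then $S$ is torsion-free of rank one, $X\sim\Lambda\oplus M\oplus M$ with $M$ torsion, and
$$\ch(S/\bH)=c_\pi\cdot\mathcal E\cdot\ch(M).$$
\end{Theorem}

Theorem \ref{twisted} extends Theorem \ref{B} to ring class twists. It has the following consequence.

\begin{Theorem}\label{Dc}
Suppose that $E$ has good ordinary reduction at $2$. Let $\chi$ be a ring class character of $K$ of $2$-power order and of conductor prime to $N$. If the Bloch--Kato Selmer group $H^1_\f(K,V_2(E)\otimes\chi)$ has dimension one, then $\ord_{s=1}L(E/K,\chi,s)=1$.
\end{Theorem}

Theorem \ref{A} rests only on published results. Theorems \ref{B}--\ref{Dc} also use the main theorems of two preprints, which are stated in Theorem \ref{inputs}. These are Smith's theorem on Selmer coranks of quadratic twists \cite{Smi}, and OpenAI's $2$-part of the Birch and Swinnerton-Dyer formula in corank at most one \cite{OAI}. Without them our argument shows that \eqref{MC} at $p=2$ is equivalent to the $2$-part of that formula for any one twist $E^d/K$ as in Proposition \ref{central}. We do not prove the opposite divisibility for odd $p$.

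Here is the plan. To a ring class character $\chi$ of $p$-power order we attach an index $u_\chi$, which is the ratio of the two sides of a twisted main conjecture. We show that $u_\chi$ is integral by changing local conditions until the Selmer group over the residue field of a given height-one prime has dimension one. When $E[p]$ is reducible this is done on its two constituents, so no vanishing of a $\mu$-invariant is needed. We then compare the indices of different characters in characteristic $p$, and find that if one is a unit then so are the others. For $p=2$ we may take $\chi$ quadratic and of analytic rank one. In that case the Gross--Zagier formula computes the constant term of $u_\chi$.

Several of the tools are borrowed. Lowering Selmer ranks by transverse conditions is the method of Kolyvagin, as developed in \cite{MR,How}. Ultraprimes were introduced into the subject by Sweeting \cite{Swe}; see also \cite{LZ}. Determinants of Selmer complexes are used for Heegner points in \cite{CS1,CS2}. The closest earlier argument at $p=2$ is in \cite{OAI}, where determinants are preserved under changes of local conditions and the property of being a unit is transferred between quadratic twists. Congruences modulo $2$ between Heegner points of quadratic twists appear in \cite{KL}. Sun \cite{Sun} uses such twists to produce nonzero $2$-primary Kolyvagin classes, and Burungale and Tian \cite{BT} carry out Kolyvagin's method at $2$ for Kato's Euler system.

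\bigskip
We keep the following conventions. Frobenius elements are arithmetic, $a_q$ is the trace of Frobenius at $q$, and $\tau\in G_\Q$ is a complex conjugation. The Weil pairing on $T$ is denoted $e$. For $v\mid p$, $T_v^+\subset T$ is the Tate module of the formal group, and $T_v^-=T/T_v^+$. A \emph{Lagrangian} is a direct summand which equals its orthogonal complement.

Three standard facts on ring class fields are used without comment. An element of $G_\Q$ outside $G_K$ acts on them as an involution. The primes above $p$ have open inertia groups in $\Gamma$. A prime which splits in $K$ has infinite decomposition group in $\Gamma$.

\section{Kolyvagin systems}\label{KS}

In this section $p$ is any prime of good ordinary reduction, and $\alpha$ is the unit root of $x^2-a_px+p$. Fix a squarefree integer $m_0$ prime to $NpD$ whose prime factors all satisfy $q\equiv(D/q)\pmod p$. Let $L=K[m_0p^\infty]$, and let $\Sigma$ be the set of primes of $K$ dividing $Npm_0$. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$. We now write $\Lambda=\cO[[\Gamma]]$, with maximal ideal $\gm$, and $\Omega=\Lambda/\varpi\Lambda$.

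A \emph{character} will mean a homomorphism $\chi:\Gal(L/K)\to\cO^\times$ of finite $p$-power order. Put
$$\Psi(g)=\chi(g)[g]^{-1}\in\Lambda^\times,\qquad \bT=T\otimes\Lambda(\Psi),\qquad \bT^\pm_v=T^\pm_v\otimes\Lambda(\Psi).$$
The module $\bTb=\bT/\varpi\bT$ is independent of $\chi$. The Weil pairing identifies $\bT^*=\Hom(\bT,\Lambda(1))$ with $T\otimes\Lambda(\Psi^{-1})$.

The letter $\gp$ denotes a prime of $\Lambda$ of height at most one. We write $k(\gp)$ for its residue field, $\psi$ for the reduction of $\Psi$, and $V_\gp=\bT\otimes k(\gp)$.

\subsection{Ultraprimes}

We need only the following information about the image of Galois.

\begin{Lem}\label{image}\
\begin{enumerate}
\item The $G_K$-module $T\otimes\bar\Q_p$ is irreducible. It is not isomorphic to its twist by any nontrivial finite order character of $\Gal(L/K)$.
\item Some $\gamma_0\in G_K$ acts trivially on $T$ and has infinite order in $\Gamma$. Some element of $G_L$ acts on $T$ as a scalar different from $1$.
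\end{enumerate}
\end{Lem}

\begin{proof}
By \cite{Ser} and the theory of complex multiplication, the image of $G_K$ is open either in $GL_2(\Z_p)$ or in the normalizer of the Cartan subgroup attached to a CM field $K'$. In the second case a prime ramified in $K'$ divides $N$, so $K'\not\subset L$. In both cases $T\otimes\bar\Q_p$ is therefore irreducible over every finite subextension of $L/K$. This gives (a).

In both cases, moreover, the closed commutator subgroup of the image is open in the subgroup of determinant one. So the only $\Z_p$-extension of $K$ inside $K(E[p^\infty])$ is the cyclotomic one. Hence $L\cap K(E[p^\infty])$ is finite over $K$, which gives (b).
\end{proof}

In particular, some central element of $\Gal(L(E[p^\infty])/K)$ acts on $V_\gp$ as a scalar different from $1$. It follows that $H^0(K,V_\gp)=0$.

Fix a nonprincipal ultrafilter on the positive integers.

\begin{Def}
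An \emph{ultraprime} $\ell$ is a sequence of primes $\ell_i\nmid Npm_0D$, each equipped with a place of $\bar\Q$, a Frobenius element $F_i\in G_\Q$ at that place, and an inertia element $\sigma_i$ which generates tame inertia. We require that $F_i=\tau$ on $K(E[p^{i+1}])$, and we put $\varphi_i=F_i^2$.

Let $\pn$ be the collection of finite sets of ultraprimes whose $i$-th terms are distinct for every $i$. We write such sets as products. Thus $1$ is the empty set, and $n\in\pn$ gives squarefree integers $n_i$.
\end{Def}

Each $\ell_i$ is inert in $K$, and $p^{i+1}$ divides $\ell_i+1$ and $a_{\ell_i}$.

Fix $n\in\pn$. Let $W$ be a finite $\Lambda$-module with an action of $G_K$ unramified outside $\Sigma$. Let $C(K,W)$ be the ultraproduct of the continuous cochain complexes $C(G_{K,\Sigma n_i},W)$. Define $C(K_v,W)$ in the same way for $v\in\Sigma$ or $v\in n$. For finitely generated $W$, take the inverse limit of the complexes for the modules $W/\gm^aW$. We denote the cohomology by $H^*(K,W)$ and $H^*(K_v,W)$. Cohomology with coefficients in $k(\gp)$ is defined by tensoring these complexes with $k(\gp)$.

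\begin{Prop}\label{patch}
Let $W$ be free of finite rank over a quotient $R$ of $\Lambda$.
\begin{enumerate}
\item The complexes above have flat terms, are perfect over $R$, and commute with passage to quotients of $R$.
\item They satisfy local duality, Poitou--Tate duality, and the local and global Euler characteristic formulas.
\item For $v\in\Sigma$, and globally for $n=1$, they compute the usual cohomology. Replacing $n$ by $n\ell$ and imposing the unramified condition at $\ell$ gives a quasi-isomorphic global complex.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $C(B)$ be one of these complexes for $W\otimes_RB$. This is an exact $R$-linear functor of the finite module $B$. By the Artin--Rees lemma it remains exact on finitely generated modules. Hence $C(B)=C(R)\otimes B$, and the terms of $C(R)$ are flat.

For finite $B$ the cohomology at the $i$-th stage vanishes above degree $2$, since $K$ has no real place. Its order is bounded independently of $i$, since the number of ramified primes is bounded. Thus $H^a(C(B))$ is finite. For general $B$ it is an inverse limit of finite groups, and it is finitely generated by Nakayama's lemma and induction on $\dim B$. So $C(R)$ has finitely generated cohomology and Tor-amplitude in $[0,2]$. This proves (a).

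Restriction, cup products and invariant maps pass to the limit. A map of perfect complexes is a quasi-isomorphism if it is one modulo $\gm$, and Euler characteristics can be computed modulo $\gm$. This reduces (b) and (c) to the classical statements for finite modules, for which see \cite[Chapters 5 and 7]{Nek}.
\end{proof}

\subsection{Selmer complexes}

Call a prime $q\mid m_0$ \emph{special} if it is inert in $K$ and $p\mid a_q$. At a special prime choose $F$, $\sigma$ and $\varphi=F^2$ as above. Since $p\mid q+1$, the group $G_{K_q}$ acts trivially on $\bTb$.

Suppose either that $\ell$ is an ultraprime and $W=\bT$, or that $\ell$ is special and $W=\bTb$. The local action is trivial, and $c\mapsto(c(\varphi),c(\sigma))$ identifies $H^1(K_\ell,W)$ with $W\oplus W$. The \emph{finite} and \emph{transverse} submodules are
$$H_\f=\{c: c(\sigma)=0\},\qquad H_\tr=\{c: c(\varphi)=0\}.$$
We let $F$ and $\tau$ act on $W$ through the factor $T$ alone. Then $F^2=1$ and $\det F=-1$.

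The rule $c^\tau(g)=\tau c(\tau g\tau)$ identifies $H^1(K,W)$ with $H^1(K,W^*)$. For $g\in G_{K_\ell}$ we have $c^\tau(g)=\Psi(\tau F)\,Fc(F^{-1}gF)$. So at $\ell$
\begin{equation}\label{conj}
(c^\tau(\varphi),c^\tau(\sigma))=\Psi(\tau F)\cdot(Fc(\varphi),-Fc(\sigma)).
\end{equation}
The cup product on $H^1(K_{\ell_i},\Z/p^i\Z)$ is perfect and alternating. For $p=2$ this uses $\mu_{2^{i+1}}\subset K_{\ell_i}$. The same holds at a special prime with $i=1$. Consequently the local invariant of $c\cup c'^\tau$ at $\ell$ is
\begin{equation}\label{form}
\langle c,c'\rangle=\beta\big(e(c(\varphi),Fc'(\sigma))+e(c(\sigma),Fc'(\varphi))\big)
\end{equation}
for a unit $\beta$. The form $e(s,Ft)$ is symmetric. So \eqref{form} is a perfect symmetric form, $\langle c,c\rangle$ is always divisible by $2$, and $H_\f$ and $H_\tr$ are Lagrangian.

A submodule $Y\subset H^1(K_\ell,W)$ defines a subcomplex $[W\xrightarrow{0}Y]$ of $C(K_\ell,W)$, in degrees $0$ and $1$. We call it the local condition $Y$.

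\begin{Def}
Let $C(n)=C_\chi(n)$ be the Selmer complex
$$\mathrm{Cone}\Big(C(K,\bT)\oplus\bigoplus_vU_v\to\bigoplus_vC(K_v,\bT)\Big)[-1],$$
where $v$ runs over $\Sigma$ and $n$. For $v\mid p$ take $U_v=C(K_v,\bT_v^+)$. For the other $v\in\Sigma$ take the complex $U_v=[\bT\to Z^1(K_v,\bT)]$ of ordinary continuous cochains. For $v\in n$ take the transverse condition.
\end{Def}

The module $Z^1(K_v,\bT)$ is finitely generated and reflexive, and therefore free. So $C(n)$ is a perfect complex with flat terms.

\begin{Lem}\label{local}
Let $v\in\Sigma$ be prime to $p$. Then $H^0(K_v,\bT)=0$, the other local cohomology groups are torsion, and the following hold.
\begin{enumerate}
\item If $v$ is split, then $U_v\simeq[\bT^{I_v}\xrightarrow{1-\Frob_v}\bT^{I_v}]$. The determinant $E_v$ of this map is nonzero modulo $\varpi$.
\item If $v$ is inert and not special, then $U_v$ is acyclic.
\item If $v$ is special and $\chi$ is unramified at $v$, then $U_v\otimes\Omega$ is the condition $H_\f$. If $\chi$ is ramified at $v$, it is the condition $c(\varphi)=\Phi c(\sigma)$, where $\Phi$ is a polynomial in $F$ which depends only on $v$ and $\chi(\sigma)$.
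\end{enumerate}
In cases (a) and (b), no subquotient of $V_{(\varpi)}$ has any cohomology over $K_v$.
\end{Lem}

\begin{proof}
In (a), $\Frob_v$ has infinite order in $\Gamma$. It therefore has no invariants on $B\otimes\Lambda(\Psi\chi^{-1})$ for any finitely generated $\cO$-module $B$ with a Frobenius action. Apply this to the inertia cohomology of $T\otimes\chi$, and use inflation-restriction. In (b), $F$ has characteristic polynomial $x^2-a_qx-1$ on $E[p]$ with $a_q\ne0$, so $1$ is not an eigenvalue of $\varphi$. In both cases the subquotients of $V_{(\varpi)}$ and their duals have no invariants. They then have no cohomology, by duality and the Euler characteristic formula.

In (c), the eigenvalues of $F^2$ on $T$ have absolute value $q$, so $\bT[1/p]$ has no local cohomology. Put $\zeta=\chi(\sigma)$. The cocycles in $\bT$ are thus the coboundaries of those $x\in\bT[1/p]$ for which $(F^2-1)x$ and $(\zeta-1)x$ lie in $\bT$. If $\zeta=1$, evaluation at $\varphi$ identifies $Z^1$ with $\bT$. If $\zeta\neq1$, then
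$$\Phi=\frac{F^2-1}{\zeta-1}=\frac{a_qF-(q+1)}{\zeta-1}$$
has integral coefficients, and evaluation at $\sigma$ identifies $Z^1$ with $\bT$.
\end{proof}

\begin{Prop}\label{dual}
The complex $C(n)\otimes k(\gp)$ has cohomology only in degrees $1$ and $2$. Its $H^1$ is a subspace $\Sel_\gp(n)$ of $H^1(K,V_\gp)$, defined by local conditions which $c\mapsto c^\tau$ carries to their exact annihilators. The pairing $(h,c)\mapsto h\cup c^\tau$ between $H^2$ and $H^1$ is perfect.
\end{Prop}

\begin{proof}
The cone of $U_v\to C(K_v,\bT)$ has no cohomology in degrees $\le0$, and this remains true after tensoring with $k(\gp)$. For $v\in n$ this is clear. For $v\in\Sigma$ prime to $p$ the cone is $H^2(K_v,\bT)[-2]$, and $\Lambda_\gp$ has global dimension at most one. For $v\mid p$ we need
\begin{equation}\label{noexc}
H^0(K_v,\bT_v^-\otimes k(\gp))=0.
\end{equation}
If this failed, $\psi$ would be unramified at $v$, and so of finite order. Then $k(\gp)$ would have characteristic zero and $\alpha$ would be a root of unity, which it is not. Thus $H^0$ vanishes, and $H^1$ is a subspace of $H^1(K,V_\gp)$ defined by local conditions.

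Define $U_v^*$ for $\bT^*$ by the same recipe. Conjugation by $\tau$ interchanges the two systems of conditions. The cup product of $U_v$ and $U^*_v$ is zero in the truncation of $C(K_v,\Lambda(1))$ to degrees $\ge2$. For $v\in\Sigma$ prime to $p$ this holds because $H^1(K_v,\bT)$ is torsion.

Over $\Lambda_\gp$ the two conditions are exact orthogonal complements in the sense of \cite[\S6.2]{Nek}. For $v\mid p$ and $v\in n$ this is because $T_v^+$ and $H_\tr$ are Lagrangian. For the other $v$ it is the local duality between the torsion modules $H^1(K_v,\bT)_\gp$ and $H^2(K_v,\bT^*)_\gp$. The rest now follows from the duality theorem for Selmer complexes \cite[Theorem 6.3.4]{Nek}, which is a formal consequence of Proposition \ref{patch}(b).
\end{proof}

Hence $C(n)_\gp$ is self-dual, and it is represented in degrees $1$ and $2$ by a square matrix of size $\dim\Sel_\gp(n)$. The proof also shows that $H^1(C(n))\subset H^1(K,\bT)$. The latter module is torsion-free, because $H^0(K,\bT/\gp\bT)=0$ for all $\gp$.

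By a \emph{pivot} we mean an ultraprime $q\notin n$ with $nq\in\pn$, or else, when $\gp=(\varpi)$, a special prime $q$. Write $\Sel_\gp(n)_q$ and $\Sel_\gp(n)^q$ for the Selmer groups with the zero condition and with no condition at $q$. By global duality the image of $\Sel_\gp(n)^q$ in the four-dimensional space $H^1(K_q,V_\gp)$ is Lagrangian.

\subsection{Heegner points}

For $r$ squarefree and prime to $NpD$, and for $j\ge1$, put
$$z_{r,j}=\alpha^{-j}\big(y_{rp^j}-\alpha^{-1}y_{rp^{j-1}}\big)\in E(K[rp^j])\otimes\Z_p.$$
We recall the standard relations; see \cite[\S3]{PR} and \cite[Proposition 3.7]{Gro}. These points are norm-compatible in $j$.

Let $j\ge2$. The group $\pg_r=\Gal(K[rp^j]/K)$ contains $G_r=\Gal(K[rp^j]/K[p^j])=\prod_{q\mid r}G_q$. Here $G_q$ is the inertia group at $q$, and it is cyclic of order $q-(D/q)$. For $q\nmid r$ we have
\begin{equation}\label{norm}
\Norm_{G_q}z_{rq,j}=\begin{cases}a_qz_{r,j}&\text{if $q$ is inert,}\\ (a_q-\Frob_v-\Frob_v^{-1})z_{r,j}&\text{if $q=v\bar v$.}\end{cases}
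\end{equation}
If $q$ is inert, then at every place above $q$ the reduction of $z_{rq,j}$ is the image under Frobenius of the reduction of $z_{r,j}$.

The ring class fields may contain torsion points of $E$. We therefore take derivatives in a universal module, in the manner of \cite[Chapter 4]{Rub}. For split $q$ let $\cU_q=\Z_p[G_q]x_q$. For inert $q$ let
$$\cU_q=\big(\Z_p[G_q]x_q\oplus\Z_px_q^0\big)\big/\big(\Norm_{G_q}x_q-a_qx_q^0\big).$$
These are free $\Z_p$-modules, and so is
$$\cU(r)=\Z_p[\pg_r]\otimes_{\Z_p[G_r]}\bigotimes_{q\mid r}\cU_q.$$
By \eqref{norm} there is a $G_K$-map $\cU(r)\to E(\bar K)\otimes\Z_p$ which sends the tensor with factors $x_q$ for $q\mid r'$ and $x_q^0$ for $q\mid r/r'$ to $z_{r',j}$. For inert $\ell\nmid r$, tensoring with $x_\ell^0$ embeds $\cU(r)$ in $\cU(r\ell)$, compatibly with these maps.

Let $\hat E$ be the inverse limit of $E(\bar K)\otimes\Z_p$ under multiplication by $p$. It is an extension of $E(\bar K)\otimes\Z_p$ by $T$. Pulling back gives an extension of free $\Z_p$-modules
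$$0\to T\to\tilde\cU(r)\to\cU(r)\to0,$$
unramified outside $Npr$. For every finite $\Z_p[G_K]$-module $B$ we obtain a connecting map
$$\delta:H^0(K,\cU(r)\otimes B)\to H^1(K,T\otimes B),$$
which is natural in $B$.

Let $m$ be the product of the primes $q\mid m_0$ at which $\chi$ is ramified. For $q\mid m$ put $\nu_q=\chi(\sigma)-1$ if $q$ is special, and $\nu_q=1$ otherwise. Set $\nu_\chi=\prod\nu_q$ and
$$w_q=\nu_q^{-1}\sum_{g\in G_q}\chi(g)\,gx_q.$$
For an inert prime $\ell$ let $D_\ell=\sum_{a=1}^\ell a\sigma^a$. If $q\mid m$ is special and $\zeta=\chi(\sigma)$, then
\begin{equation}\label{wq}
w_q=\frac{a_q}{\zeta-1}x_q^0+\sum_{a=1}^q\frac{\zeta^a-1}{\zeta-1}\sigma^ax_q\equiv\frac{a_q}{\zeta-1}x_q^0+D_qx_q\pmod\varpi.
\end{equation}
So in all cases $w_q\in\cU_q\otimes\cO$.

Put $\Lambda_i=\cO[\Gal(K_i/K)]$, with $G_K$ acting through $\Psi$. Choose $j=j(i)\ge2$ so that $K_i\subset K[p^j]$ and so that each of the finitely many characters factors through $K[m_0p^j]$. Let $t\in\varpi\cO$ be nonzero. Let $s$ be a squarefree product of inert primes $\ell\nmid Npm$ for which $t$ divides $\ell+1$ and $a_\ell$. Put
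$$\theta_s=\sum_{g\in\pg_{ms}/G_{ms}}g\cdot\Big(\bigotimes_{q\mid m}w_q\otimes\bigotimes_{\ell\mid s}D_\ell x_\ell\Big)\in\cU(ms)\otimes\Lambda_i,$$
using the diagonal action and any coset representatives. Since $(\sigma-1)D_\ell x_\ell=(\ell+1)x_\ell-a_\ell x_\ell^0$, the class of $\theta_s$ modulo $t$ is $G_K$-invariant and independent of the representatives. Define
$$\kappa_{s,i,t}=\delta(\theta_s)\in H^1(K,T\otimes\Lambda_i/t).$$

The next computation is an adaptation of \cite[Proposition 4.4]{McC}.

\begin{Lem}\label{fs}
At a prime $\ell$ for which $s\ell$ is as above,
$$\kappa_{s\ell,i,t}(\sigma)=F\kappa_{s,i,t}(\varphi).$$
If $t$ divides $\ell(\ell+1)/2$, then also $\kappa_{s\ell,i,t}(\varphi)=0$.
\end{Lem}

\begin{proof}
Reduction at the chosen place gives a map $\rho:\hat E\to T\otimes\Q_p$ which is the identity on $T$ and commutes with $G_{K_\ell}$. Write $\theta_{s\ell}=D_\ell\xi$. Let $\eta$ be obtained from $\xi$ by replacing $x_\ell$ with $x_\ell^0$, so that $\eta$ is the image of $\theta_s$. By the congruence following \eqref{norm}, we may choose lifts $\tilde\xi,\tilde\eta\in\tilde\cU(ms\ell)\otimes\Lambda_i$ with $\rho(\tilde\xi)=F\rho(\tilde\eta)$.

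The element $(\sigma-1)D_\ell\tilde\xi-(\ell+1)\tilde\xi+a_\ell\tilde\eta$ lies in $T\otimes\Lambda_i$ and reduces to $\kappa_{s\ell,i,t}(\sigma)$. It equals its image under $\rho$, which is $(a_\ell-(\ell+1)F)\rho(\tilde\eta)$. Now
$$F(a_\ell-(\ell+1)F)=-\ell(F^2-1),$$
and $(F^2-1)\rho(\tilde\eta)=(\varphi-1)\tilde\eta$ reduces to $\kappa_{s,i,t}(\varphi)$. As $\ell\equiv-1$ and $F^2\equiv1$ modulo $t$, this proves the first claim. Applying $\rho$ again gives $(\varphi-1)D_\ell\tilde\xi=\frac{\ell(\ell+1)}2(\varphi-1)\tilde\xi$, which proves the second.
\end{proof}

For $n\in\pn$, the sequence $(\kappa_{n_i,i,p^i})_i$ defines a class $\kappa_n=\kappa_n(\chi)\in H^1(K,\bT)$. By construction, $\nu_\chi\kappa_1$ is the limit of the Kummer images of the points $\sum_{g\in\pg_m}gz_{m,j}\otimes\Psi(g)$.

\begin{Prop}\label{system}
We have $\kappa_n\in H^1(C(n))$. For $n\ell\in\pn$ we have $\kappa_{n\ell}(\sigma)=F\kappa_n(\varphi)$ at $\ell$.
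\end{Prop}

\begin{proof}
By Lemma \ref{fs}, only the condition at $v\mid p$ remains to be checked. For $j'>j$ the extension $K[rp^{j'}]/K[rp^j]$ is totally ramified above $p$. So the reduction of any conjugate of $z_{r,j}$ is divisible by $p^{j'-j}$ in a finite $p$-group which is independent of $j'$. It is therefore zero.

It follows that reduction at $v$ gives a $G_{K_v}$-map $\tilde\cU(r)\to T_v^-$ which extends $T\to T_v^-$. Hence every class in the image of $\delta$ vanishes in $H^1(K_v,T_v^-\otimes B)$.
\end{proof}

We write $\bar\kappa_n$ for the image of $\kappa_n$ in $H^1(K,\bTb)$.

\begin{Prop}\label{cong}
If $\chi'/\chi$ is unramified outside $p$, then $\bar\kappa_n(\chi')=\bar\kappa_n(\chi)$. Suppose instead that $\chi'/\chi$ is unramified outside $pq$, where $\chi'$ is ramified at $q\mid m_0$ and $\chi$ is not.
\begin{enumerate}
\item If $q$ is not special, then $\bar\kappa_n(\chi')=b_q\bar\kappa_n(\chi)$. Here $b_q=a_q$ if $q$ is inert, and $b_q=a_q-\Psi(\Frob_v)-\Psi(\Frob_v)^{-1}$ if $q=v\bar v$.
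\item If $q$ is special, then $\bar\kappa_n(\chi')(\sigma)=F\bar\kappa_n(\chi)(\varphi)$ at $q$.
\end{enumerate}
\end{Prop}

\begin{proof}
Modulo $\varpi$, the element $\theta_s$ depends on $\chi$ only through the $w_q$. This gives the first claim. In (a) we have $w_q\equiv\Norm_{G_q}x_q$. Now use \eqref{norm}, noting that $g\otimes1$ acts on the invariants of $\cU(r)\otimes\Lambda_i/\varpi$ as $\Psi(g)^{-1}$.

In (b), formula \eqref{wq} shows that $\kappa_{s,i,\varpi}(\chi')$ is the sum of $\kappa_{sq,i,\varpi}(\chi)$ and a multiple of $\kappa_{s,i,\varpi}(\chi)$. The last class is unramified at $q$. Apply Lemma \ref{fs} with $t=\varpi$.
\end{proof}

\subsection{Choosing primes}

We call a class \emph{generic} if it has coefficients in $V_{(0)}$ for some character.

\begin{Lem}\label{cheb}
Fix $n\in\pn$.
\begin{enumerate}
\item Let finitely many nonzero global classes be given. Each may have coefficients in $V_\gp$, for any $\chi$ and $\gp$, or in a subquotient of $V_{(\varpi)}$ defined over $\cO/\varpi$, or in the dual of such a subquotient. Then there is an ultraprime $\ell$, with $n\ell\in\pn$, at which all of them are nonzero.
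\item Let $Z\subset H^1(K,V_\gp)$ have dimension at least $2$, and let $0\ne c_0\in Z$. Assume either that $\gp=0$, or that $T\otimes k(\gp)$ is an irreducible $G_\Q$-module and $Z$ has Lagrangian image at some pivot. Then $\ell$ can be chosen so that $Z\to H_\f$ is surjective and nonzero on $c_0$, and so that finitely many given nonzero generic classes are nonzero at $\ell$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\bG$ be the group of sequences in $G_K$. It acts on the coefficients through the limit along the ultrafilter. Let $\bG_0$ be the subgroup of sequences which fix $L(E[p^\infty])$. Our $1$-cochains are determined by the functions they define on $\bG$. So $H^1(K,W)$ embeds in the abstract group cohomology $H^1(\bG,W)$, for each module $W$ in question.

By Lemma \ref{image}, some $z$ which is central modulo $\bG_0$ acts on $W$ as a scalar different from $1$. A cocycle $c$ which vanishes on $\bG_0$ satisfies $(z-1)c(g)=(g-1)c(z)$, and so is a coboundary. Thus restriction to $\bG_0$ is injective, for $W$ and for its quotients.

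For $h\in\bG_0$ put
$$\lambda_h(c)=c((\tau h)^2)=c(h)+c(\tau h\tau).$$
This is additive in $h$. Given $h=(h_i)$ and finitely many classes, there is an ultraprime at which $c(\varphi)=\lambda_h(c)$ for all of them. To see this, represent the classes modulo $\gm^a$ by sequences of cochains, after clearing denominators. Take a finite Galois extension of $\Q$ which contains $K(E[p^{i+1}])$ and through which the $i$-th cochains for $a\le i$ factor. Then use the Chebotarev theorem to make $F_i=\tau h_i$ on that field.

It remains to choose $h$. There are two cases.

\emph{Case 1: $\psi^2\ne1$.} For $g\in G_K$ we have
\begin{equation}\label{sep}
\lambda_{ghg^{-1}}(c)=g\,c(h)+(\tau g\tau)\,c(\tau h\tau).
\end{equation}
Some element of $k(\gp)[G_K]$ acts as $1$ on $W$ and as $0$ on its $\tau$-conjugate. If $\psi$ has infinite order, one may take a polynomial in $\gamma_0$. If $\psi$ has finite order, this follows from Lemma \ref{image}(a). Hence the maps $\lambda_h$ have the same $k(\gp)$-span as the evaluations $c\mapsto c(h)$.

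\emph{Case 2: $\psi^2=1$.} Here the characteristic is zero and $W=W^*$. Write $c=c^++c^-$ with $(c^\pm)^\tau=\pm c^\pm$. Then
$$\lambda_h(c)=(1+\tau)c^+(h)+(1-\tau)c^-(h).$$
The module $W$ is absolutely irreducible, and the nonzero components of $c$ remain linearly independent on $\bG_0$. So the values $\lambda_h(c)$ span the sum of those $\tau$-eigenlines $W^\pm$ for which $c^\pm\ne0$.

In both cases $h\mapsto\lambda_h(c)$ is nonzero when $c\ne0$. Its image is infinite. This is automatic in characteristic zero, and in characteristic $p$ it follows from \eqref{sep} for the powers of $\gamma_0$. A group is not a finite union of subgroups of infinite index, by a lemma of B.~H.~Neumann. This proves (a).

For (b), let $\mathcal V\subset\Hom(Z,V_\gp)$ be the span of the $\lambda_h$. Its members have no common kernel. Suppose that none of them is surjective. A linear space of maps of rank at most one has a common kernel of codimension one or a common image. So all members of $\mathcal V$ take values in one line $W_1$.

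In Case 1, $W_1$ is spanned by the values $c(h)$, and so it is $G_K$-stable. This is impossible if $\gp=0$. Otherwise, $Z$ maps to zero in $H^1(\bG,V_\gp/W_1)$, so its image at the pivot is $W_1\oplus W_1$. By \eqref{form}, this space is isotropic only if $FW_1=W_1$. Then $W_1$ is $G_\Q$-stable, contrary to the hypothesis.

In Case 2, $Z$ lies in one eigenspace of $c\mapsto c^\tau$. By \eqref{conj}, its image at the pivot is $W^+\oplus W^-$ or $W^-\oplus W^+$. Neither of these is isotropic.

So $\mathcal V$ contains a surjection. As $k(\gp)$ is infinite, it contains one which is nonzero on $c_0$. Hence for some $c_1\in Z$ the quadratic form $\lambda\mapsto e(\lambda(c_0),\lambda(c_1))$ is nonzero on $\mathcal V$. A quadratic form which vanishes on an additive subgroup vanishes on its span. So this form is nonzero at some $\lambda_h$.

Finally, choose $h'$ as in (a) for the given generic classes. For all but finitely many integers $a$, the element $h(h')^{pa}$ has all the required properties.
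\end{proof}

At $p=2$ a skew-symmetric pairing on a torsion module need not be alternating. We therefore obtain the structure of $H^2$ from a pair of Lagrangians, as in the model of \cite{BKLPR}.

\begin{Prop}\label{structure}
Let $\gp$ have height one. The torsion submodule of $H^2(C(n))_\gp$ has the form $M_\gp\oplus M_\gp$. In particular, $\dim\Sel_\gp(n)-\dim\Sel_{(0)}(n)$ is even and nonnegative.
\end{Prop}

\begin{proof}
By Lemma \ref{cheb}(a) there is a finite set of new ultraprimes such that no nonzero class of $\Sel_\gp(n)$ vanishes at all of them. Let $H$ be the sum of the modules $H^1(K_\ell,\bT)_\gp$ over this set, and let $Y'$ be the sum of their finite submodules.

Relax the conditions at these ultraprimes. By duality, the resulting complex has cohomology modulo $\gp$ only in degree one. Its $H^1$ over $\Lambda_\gp$ is thus a free module $Y$. The map $Y\to H$ is injective modulo $\gp$, and $C(n)_\gp\simeq[Y\to H/Y']$. So $Y$ is a direct summand of half the rank. It is isotropic by global reciprocity, and hence Lagrangian. We have $H^2(C(n))_\gp=H/(Y+Y')$.

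If $\langle y,y'\rangle$ is a unit for some $y\in Y$ and $y'\in Y'$, we may split off the plane which they span. This does not change $H/(Y+Y')$. We may therefore assume that $Y\equiv Y'$ modulo $\gp$.

Since $\langle c,c\rangle$ is always divisible by $2$, the module $Y'$ has an isotropic complement $Y''$. Then $Y$ is the graph of a skew-symmetric map $Y'\to Y''=\Hom(Y',\Lambda_\gp)$ with cokernel $H/(Y+Y')$. This map is alternating, because $\Lambda_\gp$ has characteristic zero. Its nonzero elementary divisors therefore occur in pairs.
\end{proof}

\subsection{The index}

Let $A$ be one of $\Lambda$, $\Omega$ or $\cO$, with fraction field $Q$. Let $C$ be a perfect complex over $A$. Suppose that the cohomology of $C\otimes Q$ consists of two lines, in degrees $1$ and $2$, with a perfect pairing between them. For $0\ne x\in H^1(C\otimes Q)$ let $x^*\in H^2(C\otimes Q)$ be the dual vector. Then $x\otimes(x^*)^{-1}$ is a basis of $\det^{-1}(C)\otimes Q$.

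\begin{Def}
Let $u(C,x)\in Q/A^\times$ be the coordinate of $x\otimes(x^*)^{-1}$ with respect to an $A$-basis of $\det^{-1}(C)$. Put $u(C,0)=0$.
\end{Def}

Clearly $u(C,ax)=a^2u(C,x)$. At a height-one prime where the pairing is perfect modulo torsion,
\begin{equation}\label{length}
\ord\,u(C,x)=2\,\ord(x)+\sum_a(-1)^{a+1}\len\,H^a(C)_\tors,
\end{equation}
where $\ord(x)$ is measured in $H^1(C)$ modulo torsion. If a map $C\to C'$ respects the pairings and its cone $Z$ has torsion cohomology, then
\begin{equation}\label{cone}
u(C',x)=u(C,x)\prod_a\ch(H^a(Z))^{(-1)^{a+1}}.
\end{equation}

\begin{Lem}\label{switch}
Let $A=\Lambda$ and let $\ell$ be an ultraprime, or let $A=\Omega$ and let $\ell$ be special. Let $C$ and $C'$ be Selmer complexes for $W=\bT\otimes A$ which are self-dual over $Q$ as in Proposition \ref{dual} and which agree away from $\ell$. Suppose that their conditions at $\ell$ are $H_\f$ and $H'$, where $H'$ is isotropic and evaluation at $\sigma$ maps $H'$ isomorphically onto $W$. If their first cohomology groups over $Q$ are spanned by $x$ and $x'$, and $x'(\sigma)=Fx(\varphi)\ne0$, then $u(C,x)=u(C',x')$.
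\end{Lem}

\begin{proof}
Let $C_0$ be the complex with the zero condition at $\ell$. Over $Q$ its only cohomology is $H^2$. This is dual to the Selmer group with no condition at $\ell$, which has basis $x,x'$. Let $\xi,\xi'$ be the dual basis. The triangle $C_0\to C\to H_\f[-1]$ gives an exact sequence
$$0\to Qx\to H_\f\otimes Q\xrightarrow{\partial}H^2(C_0\otimes Q)\to Qx^*\to0,$$
in which $\xi\mapsto x^*$.

Choose $w\in H_\f\otimes Q$ with $e(x(\varphi),w(\varphi))=1$. Then $x\wedge w$ is an $A$-basis of $\det H_\f$. The class $\partial w$ pairs with $x$ to give $\pm\langle w,x\rangle=0$. It pairs with $x'$ to give $\pm\langle w,x'\rangle=\pm\beta$, by \eqref{form}. So $\partial w=\pm\beta\xi'$. It follows that $u(C,x)$ is the coordinate of $(\xi\wedge\xi')^{-1}$ with respect to a basis of $\det^{-1}(C_0)$.

For $C'$, choose $w'\in H'\otimes Q$ with $e(x'(\sigma),w'(\sigma))=1$. Then $\langle w',x'\rangle=0$ and $\langle w',x\rangle=-\beta$. So $u(C',x')$ is the same coordinate.
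\end{proof}

Say that $n$ is \emph{regular} for $\chi$ if $\dim\Sel_{(0)}(n)=1$. In that case put
$$u_\chi(n)=u(C_\chi(n),\kappa_n).$$

\begin{Prop}\label{regular}\
\begin{enumerate}
\item If $\kappa_n\ne0$, then $n$ is regular.
\item If $n$ is regular and $\Sel_{(0)}(n)$ is nonzero at $\ell$, then $n\ell$ is regular and $u_\chi(n\ell)=u_\chi(n)$.
\item If $\gp$ has height one and $\dim\Sel_\gp(n)=1$, then $n$ is regular and $u_\chi(n)\in\Lambda_\gp$. It is a unit there exactly when $\kappa_n$ has nonzero image in $\Sel_\gp(n)$. If $\Lambda/\gp$ is $\Omega$ or $\cO$, then $u_\chi(n)$ reduces to $u(C(n)\otimes\Lambda/\gp,\kappa_n\bmod\gp)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Suppose in (a) that the dimension is at least $2$. By Lemma \ref{cheb}(b), choose $\ell$ so that $\Sel_{(0)}(n)$ maps onto $H_\f$ and $\kappa_n(\varphi)\ne0$. Global reciprocity makes $\kappa_{n\ell}$ orthogonal to $H_\f$. So $\kappa_{n\ell}(\sigma)=0$, which contradicts Proposition \ref{system}.

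In (b), let $x$ span $\Sel_{(0)}(n)$, with localization $(s,0)$. The group $\Sel_{(0)}(n)^\ell$ maps isomorphically to a Lagrangian plane, spanned by $(s,0)$ and a vector $(s',t)$ with $t\ne0$. These two vectors are orthogonal, so we may take $t=Fs$. The second is isotropic, so $2e(s',s)=0$. As the characteristic is zero, we may take $s'=0$. Thus $\Sel_{(0)}(n\ell)$ is spanned by a class $x'$ with $x'(\sigma)=Fx(\varphi)$. If $\kappa_n=ax$, then $\kappa_{n\ell}=ax'$ by Proposition \ref{system}. Now apply Lemma \ref{switch}.

In (c), regularity follows from Proposition \ref{structure}. So $C(n)_\gp\simeq[\Lambda_\gp\xrightarrow{0}\Lambda_\gp]$, with a perfect pairing. If $x$ is a basis of its $H^1$, then $x\otimes(x^*)^{-1}$ is a basis of $\det^{-1}(C(n))_\gp$, and it reduces to the corresponding basis modulo $\gp$. The claims follow on writing $\kappa_n=ax$ with $a\in\Lambda_\gp$.
\end{proof}

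An extension $n'\supset n$ of a regular $n$ is \emph{admissible} for $\chi$ if it is obtained by adding ultraprimes one at a time as in (b).

\subsection{Bounding the Selmer group}

\begin{Prop}\label{lower}
Fix $\chi$, $n$, a height-one prime $\gp$ and a pivot $q$. Let $\mathcal X$ be a set of characters for which $n$ is regular. There is an extension $n'\supset n$, admissible for every member of $\mathcal X$, such that $\Sel_\gp(n')_q=0$.
\end{Prop}

\begin{proof}
Each time we apply Lemma \ref{cheb} we include a generator of the current generic Selmer group of each member of $\mathcal X$. This ensures admissibility.

Suppose first that $T\otimes k(\gp)$ is irreducible under $G_\Q$, and let $0\neq c_0\in\Sel_\gp(n)_q$. Choose $\ell$ so that $\Sel_\gp(n)^q$ maps onto $H_\f$ and $c_0$ is nonzero at $\ell$. By reciprocity, a class in $\Sel_\gp(n\ell)_q$ is orthogonal at $\ell$ to $H_\f$. It is also transverse there, so it vanishes at $\ell$. Thus $\Sel_\gp(n\ell)_q$ is a subspace of $\Sel_\gp(n)_q$ which does not contain $c_0$. We conclude by induction.

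Otherwise $\gp=(\varpi)$, and $T\otimes\cO/\varpi$ has a $G_\Q$-stable line. This gives an exact sequence $0\to W_1\to V_\gp\to W_2\to0$. Take the local conditions which define $\Sel_\gp(n)_q$, and give $W_1$ their preimages and $W_2$ their images. Let $Z_1,Z_2$ be the resulting Selmer groups, and let $Z_1^*,Z_2^*$ be the dual Selmer groups. The sequence $Z_1\to\Sel_\gp(n)_q\to Z_2$ is exact. So it suffices to make $Z_1$ and $Z_2$ vanish.

Let $Y_{v,a}$ be the condition on $W_a$ at $v$. Duality and the Euler characteristic formulas give
$$\dim Z_a-\dim Z_a^*=-1+\sum_v\big(\dim Y_{v,a}-\dim H^0(K_v,W_a)\big).$$
The pivot contributes $-1$. At the other special primes, and at the ultraprimes in $n$, the condition on $V_\gp$ is the graph of a polynomial in $F$. Since $F$ preserves $W_1$, each $Y_{v,a}$ is a line, and the contribution is $0$. The remaining primes away from $p$ contribute $0$ by Lemma \ref{local}. Above $p$ the subquotients of $V_\gp$ have no $H^0$ or $H^2$. So these primes contribute integers $d_a\ge0$ with $d_1+d_2=2$. Therefore
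$$\dim Z_a-\dim Z_a^*=d_a-2\le0,$$
and the inequality is strict for at least one index $a_0$.

Choose $\ell$ at which each nonzero group among $Z_1,Z_2,Z_1^*,Z_2^*$ is nonzero. If $Z_a^*\ne0$, reciprocity shows that passing from $n$ to $n\ell$ replaces $Z_a$ by the kernel of localization at $\ell$. So every nonzero $Z_a$ loses one dimension. Moreover $Z_{a_0}^*$ is never zero, so $Z_{a_0}$ stays zero once it has vanished. After finitely many steps both groups vanish.
\end{proof}

\begin{Thm}\label{integral}
If $n$ is regular for $\chi$, then $u_\chi(n)\in\Lambda$.
\end{Thm}

\begin{proof}
Let $\gp$ have height one. Apply Proposition \ref{lower} with $\mathcal X=\{\chi\}$ and any new ultraprime as pivot. Then $\Sel_\gp(n')$ embeds in the local condition at the pivot, which has dimension $2$. Its dimension is odd by Proposition \ref{structure}, and so equals one. Proposition \ref{regular} now gives $u_\chi(n)=u_\chi(n')\in\Lambda_\gp$. Finally, $\Lambda$ is the intersection of the rings $\Lambda_\gp$.
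\end{proof}

\subsection{Changing the character}

\begin{Thm}\label{transfer}
Suppose that $1$ is regular for both $\chi$ and $\chi'$. If $u_\chi(1)$ is a unit of $\Lambda$, then so is $u_{\chi'}(1)$.
\end{Thm}

\begin{proof}
The indices commute with extension of $\cO$, so we may enlarge $\cO$. A character of $G_q$ of $p$-power order extends to such a character of $\Gal(K[qp^2]/K)$. We can therefore remove ramification one prime at a time. This gives a chain $\chi=\chi_0,\dots,\chi_s=\chi'$ in which consecutive terms are related, in one order or the other, as in Proposition \ref{cong}.

We show by induction on $a$ that some $n$, admissible for $\chi'$ as an extension of $1$, is regular for $\chi_a$ and has $u_{\chi_a}(n)\in\Lambda^\times$. For $a=s$ this is the theorem. Throughout the proof $\gp=(\varpi)$.

Let $C^\flat_\chi(n)$ be obtained from $C_\chi(n)\otimes\Omega$ by replacing $U_v$ with the zero complex at each $v\in\Sigma$ which is prime to $p$ and not special. By Lemma \ref{local}, this does not change the cohomology over $k(\gp)$. The complex $C^\flat_\chi(n)$ depends on $\chi$ only through its restrictions to inertia at the special primes. When $\dim\Sel_\gp(n)=1$, Proposition \ref{regular}(c) and \eqref{cone} give
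\begin{equation}\label{ubar}
u_\chi(n)\bmod\varpi=u\big(C_\chi^\flat(n),\bar\kappa_n(\chi)\big)\cdot\prod_v(E_v\bmod\varpi),
\end{equation}
the product being over the split $v\in\Sigma$ prime to $p$. For $v\mid N$ the factor is independent of $\chi$. For $v\mid q\mid m_0$ it is $1$ if $\chi$ is ramified at $q$. Otherwise it is
$$1-a_q\psi(\Frob_v)+q\psi(\Frob_v)^2=-\psi(\Frob_v)b_q,$$
because $q\equiv1\pmod p$.

Suppose the claim holds for $\chi_a$. If $\chi_{a+1}/\chi_a$ is ramified at a special prime, take that prime as pivot. If not, take a new ultraprime. Enlarge $n$ by Proposition \ref{lower} for $\chi_a$, with $\mathcal X=\{\chi_a,\chi'\}$. As in the proof of Theorem \ref{integral}, the group $\Sel_\gp(n)$ for $\chi_a$ then has dimension one. It is spanned by $\bar\kappa_n(\chi_a)$, because $u_{\chi_a}(n)$ is a unit.

Suppose that the pivot is an ultraprime. Then $\chi_a$ and $\chi_{a+1}$ have the same complex $C^\flat(n)$. By Proposition \ref{cong}, the right side of \eqref{ubar} is the same for both, up to $\Omega^\times$. Indeed, at a split prime the factor $b_q^2$ from the class matches the two factors $E_v$ and $E_{\bar v}$. At an inert prime which is not special, $b_q$ is a unit.

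Suppose that the pivot is a special prime $q$. The two characters have the same group $\Sel_\gp(n)^q$, which has dimension $2$ and embeds in $H^1(K_q,V_\gp)$. Their conditions at $q$ meet in zero, by Lemma \ref{local}(c). The class $\bar\kappa_n(\chi_a)$ is nonzero at $q$, and so $\bar\kappa_n(\chi_{a+1})\ne0$ by Proposition \ref{cong}(b). Hence the group $\Sel_\gp(n)$ for $\chi_{a+1}$ also has dimension one. Lemma \ref{switch}, with $A=\Omega$, shows again that the right side of \eqref{ubar} is the same for both.

In either case $n$ is regular for $\chi_{a+1}$, and $u_{\chi_{a+1}}(n)$ reduces to a unit of $\Omega$. It lies in $\Lambda$ by Theorem \ref{integral}. So it is a unit.
\end{proof}

\section{Iwasawa theory}

We now express the index in classical terms, first for the trivial character and then for quadratic characters. Until Section \ref{mult} the reduction at $p$ is good and ordinary.

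\subsection{The trivial character}\label{trivial}

Take $\chi=1$ and $\cO=\Z_p$, and write $C=C(1)$. Shapiro's lemma identifies $H^1(K,\bT)$ with the Iwasawa cohomology of $T$. Complex conjugation gives an isomorphism $X\cong X^\iota$, so we need not distinguish between these two modules.

\begin{Lem}\label{classical}
The module $H^1(C)$ has finite index in $S$, and there is an exact sequence
\begin{equation}\label{XH}
0\to X\to H^2(C)\to\bigoplus_{v\mid p}H^2(K_v,\bT^+_v)
\end{equation}
whose last term is finite.
\end{Lem}

\begin{proof}
Let $w$ be a prime of $K_i$. If $w\nmid p$, the Kummer image is all of $H^1(K_{i,w},T)$. If $w\mid p$, it contains the image of $H^1(K_{i,w},T^+)$, with index bounded independently of $i$. The number of primes above $p$ is also bounded. This gives the first claim.

By Poitou--Tate duality, the kernel of the last map in \eqref{XH} is dual to a subgroup of $H^1(K_\infty,E[p^\infty])$. This subgroup consists of the classes which are locally trivial away from $p$ and which come from $T^+\otimes\Q_p/\Z_p$ above $p$. By \cite[Proposition 4.3]{CG} it is $\Sel_{p^\infty}(E/K_\infty)$. The last term of \eqref{XH} is dual to the $p$-primary points of the reduction of $E$ over the residue fields of $K_\infty$ above $p$. These fields are finite.
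\end{proof}

\begin{Lem}\label{module}
We have $\bH=\Lambda\kappa_1$ and $\kappa_1\ne0$.
\end{Lem}

\begin{proof}
For large $i$ there is exactly one $j$ with $K[p^j]\cap K_\infty=K_i$. Let $x_i$ be the norm of $y_{p^j}$ to $K_i$. The $i$-th component of $\kappa_1$ is $k_i=\alpha^{-j}(x_i-\alpha^{-1}x_{i-1})$. So $H_i=\Lambda k_i+H_{i-1}$, and the norm carries $H_i$ into $\Lambda k_{i-1}+pH_{i-1}$. Hence $\varprojlim H_i/\Lambda k_i=0$, which gives $\bH=\Lambda\kappa_1$.

Suppose that $\kappa_1=0$. As $\alpha$ is irrational, $x_i$ is then torsion for all large $i$. The relation $y_{p^{j-1}}=a_py_{p^j}-\Norm\,y_{p^{j+1}}$ shows that the norm of $y_{p^j}$ from $K[p^\infty]$ to $K_\infty$ is torsion for every $j$. But Cornut's theorem \cite{Cor} says that, for any $p\nmid N$, one of these norms has infinite order.
\end{proof}

So $1$ is regular for the trivial character, by Proposition \ref{regular}(a). Hence $S$ is torsion-free of rank one. Lemma \ref{classical} and Proposition \ref{structure} give $X\sim\Lambda\oplus M\oplus M$. Write $u(E,\pi)$ for $u_1(1)$. By \eqref{length},
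\begin{equation}\label{uMC}
\ch(S/\bH)^2=u(E,\pi)\cdot\ch(M)^2.
\end{equation}
In particular $u(E,\pi)$ is independent of $m_0$.

\begin{Lem}\label{isogeny}
Up to units, $u(E,\pi)/c_\pi^2$ is unchanged when $\pi$ is composed with an isogeny $\phi:E\to E'$ over $\Q$.
\end{Lem}

\begin{proof}
Take $m_0=1$. Let $p^{b^\pm}$ be the orders of the cokernels of $\phi$ on $T^\pm$, and put $b=b^++b^-=\ord_p\deg\phi$. The induced map $C\to C'$ preserves $\kappa_1$, multiplies the pairing by $\deg\phi$, and is a quasi-isomorphism after inverting $p$.

Let $Z$ be its cone. At the prime $p\Lambda$, the local terms away from $p$ vanish by Lemma \ref{local}(a). The global and local Euler characteristic formulas then give $\sum(-1)^{a+1}\len\,H^a(Z)=b-2b^-$ there. So $u$ is multiplied by $p^b\cdot p^{b-2b^-}=p^{2b^+}$.

On the other hand, over the completed maximal unramified extension of $\Z_p$ both formal groups are multiplicative. There $\phi$ is multiplication by an element of valuation $b^+$. So $\ord_pc_\pi$ increases by $b^+$.
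\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We have proved everything except (a) and (c). Part (a) follows from $X\cong X^\iota$. Every parametrization factors through the optimal one, whose Manin constant is prime to $p$ whenever $p^2\nmid N$ \cite{Ces}. Theorem \ref{integral} for the optimal curve, together with Lemma \ref{isogeny}, gives $u(E,\pi)\in c_\pi^2\Lambda$. Now (c) follows from \eqref{uMC}.
\end{proof}

\subsection{Quadratic characters}\label{quadratic}

From now on $p=2$, so $m_0$ may be any squarefree integer prime to $2ND$. Let $d\equiv1\pmod4$ be squarefree and prime to $ND$, with $d\ne1$, and assume that $d\mid m_0$. The character $\chi_d$ of $K(\sqrt d)/K$ is a ring class character of conductor $m=|d|$. The Tate module of the twist $E^d$ is $T\otimes\chi_d$. Put
$$y=\sum_{g\in\Gal(K[m]/K)}\chi_d(g)\,gy_m\in E^d(K).$$

\begin{Prop}\label{central}
Suppose that $L(E^d/K,s)$ has a simple zero at $s=1$. Then $1$ is regular for $\chi_d$. Up to a $2$-adic unit, the constant term of $u_{\chi_d}(1)$ is
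\begin{equation}\label{ratio}
\frac{[E^d(K):\Z y]^2}{\#\Sha(E^d/K)\cdot\prod_vc_v(E^d/K)},
\end{equation}
where the $c_v$ are the Tamagawa numbers. The number \eqref{ratio} is $c_\pi^2$ times the ratio of $L'(E^d/K,1)$ to the value predicted by Birch and Swinnerton-Dyer.
\end{Prop}

\begin{proof}
Let $\omega$ be a N\'eron differential on $E$, and put $\|\omega\|^2=\int_{E(\C)}|\omega\wedge\bar\omega|$. The Gross--Zagier formula, in the form of \cite[Theorem 1.1]{CST}, reads
$$L'(E^d/K,1)=\frac{\|\omega\|^2}{c_\pi^2\,m\sqrt{|D|}}\,\hat h_K(y).$$
So $y$ has infinite order. By the theorem of Gross--Zagier and Kolyvagin, applied to $E^d$ and $E^{dD}$, the group $E^d(K)$ has rank one and $\Sha(E^d/K)$ is finite.

The form $\omega/\sqrt d$ is a N\'eron differential on $E^d$, both over $\Q$ and over $K$. So the predicted value is
$$\frac{\|\omega\|^2}{m\sqrt{|D|}}\cdot\frac{\hat h_K(y)\cdot\#\Sha(E^d/K)\cdot\prod c_v}{[E^d(K):\Z y]^2}.$$
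This proves the last assertion.

Take $\cO=\Z_2$, and let $J\subset\Lambda$ be the augmentation ideal. The group $\Sel_J(1)$ is $E^d(K)\otimes\Q_2$. By Proposition \ref{regular}(c), $1$ is regular, and the constant term is $u(C_0,\kappa_1\bmod J)$, where $C_0=C(1)\otimes\Lambda/J$.

Let $f_v$ be the residue degree of $v\mid2$. Whether $2$ is split, inert or ramified, the Hecke relation at $2$ gives
$$\Norm_{K[2m]/K[m]}z_{m,1}=\prod_{v\mid2}\big(1-\alpha^{-f_v}\Frob_v\big)y_m.$$
Let $t_v$ be the number of points of the reduction of $E^d$ over the residue field of $v$. It agrees with $1-\alpha^{-f_v}\chi_d(\Frob_v)$ up to a unit. Hence, up to a unit,
\begin{equation}\label{bottom}
\kappa_1\bmod J=\nu_{\chi_d}^{-1}\prod_{v\mid2}t_v\cdot y.
\end{equation}

Let $C_\f$ be the Selmer complex of $T\otimes\chi_d$ whose condition at each $v\in\Sigma$ is the Kummer image, placed in degree one. It is self-dual over $\Z_2$. Its cohomology groups in degrees $1$, $2$ and $3$ are $E^d(K)\otimes\Z_2$ and the Pontryagin duals of $\Sel_{2^\infty}(E^d/K)$ and $E^d(K)[2^\infty]$. So \eqref{length} gives
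$$u(C_\f,y)=[E^d(K):\Z y]^2/\#\Sha(E^d/K).$$

Both $C_0$ and $C_\f$ receive a map from the Selmer complex with the zero complex as condition away from $2$, and with $H^1(K_v,T^+\otimes\chi_d)[-1]$ above $2$. We compare them by \eqref{cone}, one prime at a time.

At a split prime $v\nmid2$, the condition for $C_0$ has order $E_v\bmod J$. Up to a unit this is the number of nonsingular points of the reduction. The Kummer image is larger by the factor $c_v$. At an inert prime $v\nmid2$, the two conditions coincide. At $v\mid2$, the group $H^1(K_v,T^+\otimes\chi_d)$ consists of the points of the formal group. Its index in the Kummer image is the $2$-part of $t_v$, and by local duality this is also the order of $H^2(K_v,T^+\otimes\chi_d)$. Therefore
$$u(C_0,y)=u(C_\f,y)\prod_{v\nmid2\ \mathrm{split}}c_v^{-1}\prod_{v\mid2}t_v^{-2}.$$

The only other bad primes of $E^d$ are the inert primes $q\mid d$. There the reduction is additive and inertia acts on the Tate module as $-1$. So the $2$-part of $c_q$ is $\#E(K_q)[2]$. This is $4$ if $q$ is special and $1$ otherwise. The product of these numbers is $\nu_{\chi_d}^2$. Combining this with \eqref{bottom} gives \eqref{ratio}.
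\end{proof}

We can now state the two recent results on which the equality depends.

\begin{Thm}\label{inputs}
Let $A/\Q$ be an elliptic curve.
\begin{enumerate}
\item \textup{(Smith \cite[Theorem 1.1]{Smi})} The nonzero integers $d$ for which $\Sel_{2^\infty}(A^d/\Q)$ has corank at least $2$ form a set of density zero.
\item \textup{(OpenAI \cite[Theorem 1.1]{OAI})} Suppose that $\Sel_{2^\infty}(A/\Q)$ has corank at most one. Then this corank equals the rank and the analytic rank, $\Sha(A/\Q)$ is finite, and the Birch and Swinnerton-Dyer formula for $A$ holds up to a rational factor which is a $2$-adic unit.
\end{enumerate}
\end{Thm}

The integers $d$ allowed above have positive density, even if we prescribe whether $d\equiv1$ or $5\pmod 8$. Apply (a) to $E$ and to $E^D$. This lets us fix $d$ so that both $E^d$ and $E^{dD}$ have Selmer corank at most one. By (b), both have analytic rank at most one. The sign of $L(E^d/K,s)=L(E/K,\chi_d,s)$ is $-1$, so this function has a simple zero.

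The Weil restriction of $E^d/K$ is isogenous to $E^d\times E^{dD}$. The ratio of the two sides of the Birch and Swinnerton-Dyer formula is invariant under Weil restriction \cite{Mil1} and under isogeny \cite[I.7.3]{Mil2}. So by (b) this ratio is a $2$-adic unit for $E^d/K$. We keep this $d$, and continue to assume that $d\mid m_0$.

\begin{Thm}\label{twisted}
Let $p=2$, let $\pi$ be optimal, and let $\chi$ be any character. Then $\kappa_1(\chi)\ne0$ if and only if $H^1(C_\chi(1))$ has rank one. In that case $u_\chi(1)$ is a unit, that is,
$$\ch\big(H^2(C_\chi(1))_\tors\big)=\ch\big(H^1(C_\chi(1))/\Lambda\kappa_1(\chi)\big)^2.$$
\end{Thm}

\begin{proof}
The constant $c_\pi$ is odd. So by Theorem \ref{integral} and Proposition \ref{central}, $u_{\chi_d}(1)$ is an element of $\Lambda$ whose constant term is a unit. It is therefore a unit. By Theorem \ref{transfer}, $u_\chi(1)$ is a unit whenever $1$ is regular for $\chi$, and then $\kappa_1(\chi)\ne0$. The converse is Proposition \ref{regular}(a).
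\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Theorem \ref{twisted} to the trivial character, and use Lemmas \ref{module} and \ref{isogeny}. This gives $u(E,\pi)=c_\pi^2$ up to a unit. Now \eqref{MC} follows from \eqref{uMC}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Dc}]
We may take $\pi$ optimal. Since $\chi$ has $2$-power order, the odd part of its conductor is squarefree and prime to $D$. So we may assume that it divides $m_0$.

Let $J$ be the augmentation ideal. Then $\Sel_J(1)$ is the Bloch--Kato Selmer group, so it has dimension one. By Proposition \ref{regular}(c) and Theorem \ref{twisted}, the class $\kappa_1(\chi)$ has nonzero image in it. By the norm relations, this image is a multiple of the Kummer image of $\sum_g\chi(g)gy_r$, where $r$ is the conductor of $\chi$. That point therefore has infinite order. By \cite[Theorem 1.1]{CST}, $L'(E/K,\chi,1)$ is a nonzero multiple of its height. As the sign of the functional equation is $-1$, the zero at $s=1$ is simple.
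\end{proof}

\subsection{Multiplicative reduction}\label{mult}

Suppose now that $p=2$ divides $N$ exactly once. Then $2=v\bar v$ splits in $K$, the only units of $K$ are $\pm1$, and $E$ has no complex multiplication. The group $G_{K_v}$ acts on $T^-_v$ by the unramified character $\eta$ with $\eta(\Frob_v)=a_2=\pm1$. Let $q_E$ be the Tate period.

In Section \ref{KS}, good reduction at $p$ was used in three places: the definition of $z_{r,j}$, the proof of Proposition \ref{system}, and \eqref{noexc}. We deal with these in turn.

Let $\gn'$ be the odd part of $\gn$. For $j\ge1$ put
$$z_{r,j}=a_2^{-j}\,\pi\big([\C/\cO_{2^jr}\to\C/(\gn'\cap\cO_{2^{j-1}r})^{-1}]\big).$$
The correspondence $U_2$ carries the $j$-th CM point to the sum of the two conjugates of the next one. So the $z_{r,j}$ are norm-compatible in $j$. Applying $U_2$ to the CM point which defines $y_r$ gives
\begin{equation}\label{multnorm}
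\Norm_{K[2^jr]/K[r]}z_{r,j}=(1-a_2\Frob_w)y_r
\end{equation}
for a fixed $w\in\{v,\bar v\}$. The relations \eqref{norm} and the congruence after them come from the Hecke operators $T_q$ with $q\nmid N$, and are unchanged. We define $\kappa_n$ as before, and put $\bH=\Lambda\kappa_1$ for the trivial character.

In the proof of Proposition \ref{system}, replace reduction at $v$ by the valuation map $E(\bar K_v)=\bar K_v^\times/q_E^\Z\to\Q/\ord(q_E)\Z$. Our CM points are ordinary above $2$. They therefore lie in the smooth locus of the Deligne--Rapoport model over $\Z_2$, which maps to the N\'eron model of $E$. So all their images have valuation in the finite group $\Z/\ord(q_E)\Z$. The norm argument then applies without change.

Condition \eqref{noexc} fails exactly when $\psi\eta$ is trivial on $G_{K_v}$. Call $\gp$ \emph{exceptional} in that case. The condition is the same for $v$ and $\bar v$. It forces $\psi$ to have finite order, so $\gp$ is neither $0$ nor $(\varpi)$.

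By local duality, $H^2(K_v,\bT_v^+)$ is the quotient of $\Lambda$ by the elements $\Psi\eta(g)-1$ for $g\in G_{K_v}$. Its characteristic ideal $\mathcal E_\chi$ is the product of the exceptional primes, each taken once. For the trivial character it is generated by $\mathcal E$.

Let $C'(n)$ be obtained from $C(n)$ by truncating $U_v$ and $U_{\bar v}$ to degrees $\le1$. It agrees with $C(n)$ at each $\gp$ which is not exceptional. By \eqref{cone}, for regular $n$ we have
\begin{equation}\label{Cprime}
u(C'(n),\kappa_n)=\mathcal E_\chi^2\,u_\chi(n).
\end{equation}

\begin{Lem}\label{exceptional}
Let $\gp$ be exceptional. Then Proposition \ref{dual} holds for $C'(n)$ at $\gp$, and every $\kappa_n$ has zero image in $H^1(K,V_\gp)$.
\end{Lem}

\begin{proof}
Put $k=k(\gp)$. Over $K_v$, the module $V_\gp$ is the nonsplit extension of $k$ by $k(1)$ with class $q_E$. So it has no $H^0$ or $H^2$, and $H^1(K_v,\bT)_\gp$ is free of rank two. The new local condition is the free rank-one module $H^1(K_v,\bT_v^+)_\gp$, placed in degree one. It is orthogonal to its analogue for $\bT^*$. It therefore suffices to show that it is a direct summand of $H^1(K_v,\bT)_\gp$.

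Let $\lambda_v:K_v^\times\to\Gamma\cong\Z_2$ be the reciprocity map. The derivative of $\Psi$ at $\gp$ is a nonzero multiple of $\lambda_v$. Hence the image of $H^1(K_v,\bT^+_v)_\gp$ in the plane $H^1(K_v,k(1))$ is the line killed by $\lambda_v$. The kernel of $H^1(K_v,k(1))\to H^1(K_v,V_\gp)$ is spanned by $q_E$. So we must show that $\lambda_v(q_E)\ne0$.

Let $a$ generate a positive power of the ideal $v$. Global reciprocity gives $\lambda_v(a/\bar a)=0$. The kernel of $\lambda_v$ on the units is finite. If $\lambda_v(q_E)$ were zero, some positive power of $q_E$ would therefore be a power of $a/\bar a$. But $q_E$ is transcendental \cite{BDGP}. This proves the first claim.

For the second, note that $\psi$ is trivial on $\Delta=\Gal(K[2^jr]/K[r])$, and that $\Delta\cap G_r=1$. So modulo $\gp$ the element $\theta_s$ comes from the submodule $\Norm_\Delta\cU(r)$, where $r=ms$. This submodule is a $\Z_2$-direct summand, and it is the universal module for the points $y_{r'}$ with $r'\mid r$. By \eqref{multnorm}, its map to $E(\bar K)\otimes\Z_2$ is the endomorphism $1-a_2\Frob_w$ followed by the map defined by those points. On $G_K$-invariant elements this endomorphism acts as $1-a_2\psi(\Frob_w)^{-1}=0$. Hence $\delta(\theta_s)$ vanishes modulo $\gp$.
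\end{proof}

\begin{proof}[Proof of Theorem \ref{Cm}]
Let $\gp$ be exceptional. By the first part of the lemma, the proofs of Propositions \ref{structure}, \ref{regular}(c) and \ref{lower} apply to $C'(n)$ at $\gp$. So a regular $n$ has an admissible extension $n'$ for which $H^1(C'(n')\otimes k(\gp))$ has dimension one. By the second part of the lemma, $u(C'(n'),\kappa_{n'})\in\gp^2\Lambda_\gp$. Then \eqref{Cprime} gives $u_\chi(n)\in\Lambda_\gp$. Thus Theorem \ref{integral} holds. So does Theorem \ref{transfer}, whose proof otherwise uses only the primes $0$ and $(\varpi)$.

Choose $d$ as in Section \ref{quadratic}, with its class modulo $8$ such that $E^d$ has nonsplit reduction at $2$. Then the augmentation ideal is not exceptional for $\chi_d$. In the proof of Proposition \ref{central}, only the terms above $2$ change.

By \eqref{multnorm}, the factor $\prod t_v$ in \eqref{bottom} becomes $2$. The group $H^1(K_v,T^+\otimes\chi_d)$ is the $2$-adic completion of the group of points of the norm-one torus, that is, of the points of $E^d$ with nonsingular reduction. So it has index $c_v$ in the Kummer image. The group $H^2(K_v,T^+\otimes\chi_d)$ has order $2$. The total contribution of $v$ and $\bar v$ is therefore $2^2/(2c_v\cdot2c_{\bar v})$, and \eqref{ratio} is unchanged. Hence Theorem \ref{twisted} holds.

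Finally take $\chi=1$. Cornut and Vatsal \cite[\S\S1.3 and 4]{CV} allow $p$ to divide $N$, and show that the norm of $z_{1,j}$ to $K_\infty$ has infinite order for large $j$. So $\kappa_1\ne0$. The proof of Lemma \ref{isogeny} is unchanged, and therefore $u_1(1)=c_\pi^2$ up to a unit.

The proof of Lemma \ref{classical} still shows that $H^1(C'(1))=H^1(C(1))$ has finite index in $S$. It also gives the sequence \eqref{XH}, which says that $X=H^2(C'(1))$. Proposition \ref{structure} for $C'(1)$ gives $X\sim\Lambda\oplus M\oplus M$. By \eqref{length} and \eqref{Cprime},
$$\ch(S/\bH)^2=c_\pi^2\,\mathcal E^2\,\ch(M)^2.$$
This completes the proof.
\end{proof}

\end{document}
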